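\documentclass{article}

\usepackage{amsfonts,amsthm,amsmath,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{ThmL}{Theorem}
\renewcommand{\theThmL}{\Alph{ThmL}}
\newtheorem*{Rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}

\title{The Ricci flow on manifolds with arbitrary geometry near a point or a set of codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ricci flow starting from a metric which is controlled only outside the $s$-neighborhood of a thin set, meaning a finite set in dimension $n\geq3$ or a set of codimension at least four. No uniform bound is imposed on the curvature, volume or topology of the remaining part. We show that either the flow becomes singular within time $O(s^2)$, or the uncontrolled part leaves the diffeomorphism type unchanged and is forgotten by the flow. This extends Perelman's pseudolocality across thin sets, and shows that small connected sums and small surgeries of codimension at least four force singularities whenever they change the manifold. On an asymptotically flat manifold, any finite singular time is bounded in terms of the end alone.
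\end{abstract}

\section{Introduction}

In this article we ask how much a solution of the Ricci flow
\begin{equation}
\begin{cases}
\frac{\partial g}{\partial t}=-2\Ric,\\
g(0)=g_0,
\end{cases}
\end{equation}
can remember of a region which is attached to the rest of the manifold through a small opening. The basic example is the compact core of an asymptotically flat (AF) manifold. Seen at the scale $\sqrt t$ for $t$ large, such a manifold is Euclidean space with a very small ball cut out and something else glued in.

For the Yamabe flow $\partial_tg=-Rg$, the fate of the core is governed by the Yamabe constant $Y(M,[g_0])$, and the core may well survive at this scale.

\begin{Thm}[Chen--Wang \cite{CW}, Carron--Chen--Wang \cite{CCW}]\label{thm_yamabe}
The Yamabe flow starting from a smooth AF manifold $(M^n,g_0)$ exists for all time. If $Y(M,[g_0])<0$, then $g(t)/t$ converges locally to a metric of scalar curvature $-1$ which extends to the one-point compactification of $M$.
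\end{Thm}

As noted in \cite{CCW}, the Ricci flow behaves differently. Li \cite{Li} proved that an immortal Ricci flow on an AF manifold of order greater than $\frac{n-2}{2}$ with nonnegative, integrable scalar curvature converges to Euclidean space, and treated surgeries when $n=3$. Chen \cite{EC} proved convergence under an integral pinching of the curvature. The local counterpart of these results is Perelman's pseudolocality theorem \cite{Per}: an almost Euclidean ball stays regular for a definite time, whatever lies outside it. In all three cases the hypotheses must hold in the core, or throughout the ball. The same is true of the Ricci flow proofs of removable singularity theorems for scalar curvature, such as \cite{LT}, where the metric is continuous across the singular set. In the opposite direction, necks are known to pinch for classes of warped products \cite{Sim00,AK}, and in dimension three when they carry an essential sphere \cite{Ham95}.

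Our goal is to drop all control of the core. Manifolds will be connected and metrics smooth. A metric has \emph{bounded geometry} if it is complete with bounded curvature and positive injectivity radius. None of our constants depend on these bounds. Such a metric has a unique maximal Ricci flow with bounded curvature on compact time intervals \cite{Shi,CZ}, and this is the flow we always mean. We write $Z_s=\{d(\cdot,Z)\leq s\}$, and $|\cdot|$ for volume. A closed subset $Z$ of a closed Riemannian manifold $X^n$, $n\geq3$, is \emph{thin} if it is finite, or if $n\geq4$ and
\begin{equation}\label{eq_thin}
|Z_s\cap B(x,\rho)|\leq Cs^4\rho^{n-4}\quad\text{for all }x\in X,\ 0<s\leq\rho\leq1.
\end{equation}
Finite unions of compact submanifolds of codimension at least four are thin.

\begin{ThmL}\label{thm_closed}
Let $g(t)$, $t\in[0,T]$, be a Ricci flow on a closed manifold $X^n$, $n\geq3$, and let $Z\subset X$ be thin. For all $\epsilon>0$ and $k\in\mathbb N$ there is $\delta>0$ with the following property. Let $0<s\leq\delta$, let $(M^n,\tilde g_0)$ have bounded geometry, and suppose that there is an embedding $\Phi:X\setminus Z_s\to M$ with
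\[\|\Phi^*\tilde g_0-g(0)\|_{C^2}\leq\delta.\]
Let $\tilde g(t)$, $t\in[0,\tilde T)$, be the maximal Ricci flow starting from $\tilde g_0$. Then either
\begin{enumerate}[(1)]
\item $\tilde T\leq s^2/\delta$, or
\item $\tilde T>T$, and there is a diffeomorphism $\Psi:X\to M$ such that $\|\Psi^*\tilde g(t)-g(t)\|_{C^k}\leq\epsilon$ for all $t\in[\epsilon,T]$.
\end{enumerate}
\end{ThmL}

For example, suppose that $M$ is obtained from $X$ by a connected sum, or by a surgery of codimension at least four, at scale $s$, and is not diffeomorphic to $X$. Then \emph{every} metric on $M$ which agrees with $g(0)$ outside the surgery region becomes singular by time $Cs^2$. The order $s^2$ is optimal, since the gluing can be done with curvature $O(s^{-2})$. Theorem \ref{thm_closed} also shows that thin sets are removable singularities of the initial data; see Corollary \ref{cor_removable}. Results of that kind are known for semilinear heat equations \cite{BF} and, within a fixed conformal class, for the Yamabe flow \cite{Schulz}. Here even the underlying manifold is not prescribed.

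Theorem \ref{thm_closed} comes from the following local result, which is a pseudolocality theorem across $Z$. We denote the Euclidean metric by $g_E$.

\begin{ThmL}\label{thm_local}
Let $Z\subset\R^n$ be closed and set $\Omega=\R^n\setminus Z$. Assume that either $n=3$ and $Z=\{0\}$, or $n\geq4$ and $|Z_s\cap B(0,L)|=O(s^4)$ as $s\to0$ for every $L$. Let $(M_i^n,g_i(t))$, $t\in[0,1]$, be Ricci flows of bounded geometry. Suppose that there are embeddings $\Phi_i$ into $M_i$ of open sets exhausting $\Omega$ such that
\[\Phi_i^*g_i(0)\to g_E\quad\text{in }C^2_{loc}(\Omega).\]
Then there are embeddings $\Psi_i:B(0,L_i)\to M_i$, with $L_i\to\infty$, such that
\[\Psi_i^*g_i(1)\to g_E\ \text{ in }C^\infty_{loc}(\R^n),\qquad\Psi_i^{-1}\circ\Phi_i\to\mathrm{id}\ \text{ in }C^2_{loc}(\Omega).\]
\end{ThmL}

Returning to AF manifolds, we find that the Ricci flow has no late singularities. By a time which depends only on the end, the core has either caused a singularity or disappeared.

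\begin{ThmL}\label{thm_AF}
For all $n\geq3$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $(M^n,g_0)$ have bounded geometry and an end $\{x\in\R^n:|x|\geq\rho\}$ on which
\[\sum_{j=0}^2|x|^j|\partial^j(g_0-g_E)|\leq\delta.\]
If the Ricci flow starting from $g_0$ exists beyond time $\rho^2/\delta$, then it exists for all time. In this case, for every $t\geq\rho^2/\delta$ we have $|\Rm|\leq\epsilon/t$ on $M$, and there is a $(1+\epsilon)$-bilipschitz diffeomorphism from $(\R^n,g_E)$ to $(M,g(t))$.
\end{ThmL}

\begin{Rem}
Theorem \ref{thm_closed} is false in codimension two. Attach a small handle to a flat $2$-torus and take the product with a flat $T^{n-2}$; the resulting flow is immortal. Thus for submanifolds the result is optimal when $n=3$. When $n\geq4$ the only remaining case is codimension three, which we do not settle.
\end{Rem}

The framework of the proof is Perelman's \cite[\S10]{Per}, which combines his Harnack inequality for the conjugate heat kernel $K$ with the Euclidean logarithmic Sobolev inequality and a point selection. The new step is to read the Harnack inequality at time zero as an elliptic inequality for $\sqrt K$ on $\Omega$. This function is in $L^2$ whatever the geometry near $Z$, and sets of codimension four are removable for $L^2$ subsolutions. This is the classical threshold for essential self-adjointness of the Laplacian. The step fails when $n=3$, because $|x|^{-1}\in L^2_{loc}(\R^3)$. There we first bound the volume of the uncontrolled region, by adapting the minimal sphere arguments of Hamilton \cite{Ham95} and Colding--Minicozzi \cite{CM} to spheres which may be null-homotopic. We then use the monotonicity of $\int R_-^{3/2}$. Related gap theorems for expanding solitons are due to Chan \cite{Chan}.

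\subsection{Organization of the article}
Section \ref{sec_prelim} collects the estimates which hold away from $Z$, facts about heat kernels, and a rigidity lemma. We prove Theorem \ref{thm_local} for $n\geq4$ in Section \ref{sec_high} and for $n=3$ in Section \ref{sec_three}. Theorems \ref{thm_closed} and \ref{thm_AF} are deduced in Section \ref{sec_global}.

\section{Preliminaries}\label{sec_prelim}

We call a sequence satisfying the hypotheses of Theorem \ref{thm_local} \emph{admissible}, and identify compact subsets of $\Omega$ with their images under $\Phi_i$. Statements about such sequences are meant for large $i$, and $o(1)$ refers to $i\to\infty$. We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. By the maximum principle, all our flows satisfy
\begin{equation}\label{eq_Rlower}
R\geq-\frac{n}{2t}.
\end{equation}
Finally, $\zeta_L(x)=\zeta(x/L)$, where $0\leq\zeta\leq1$ is a fixed smooth function equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

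\subsection{Estimates away from $Z$}

\begin{Prop}[{\cite[Theorem 10.3]{Per}, \cite{CTY,Lu}}]\label{prop_pseudo}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Consider a complete Ricci flow with bounded curvature. Suppose that at time zero $|\Rm|\leq\rho^{-2}$ on $B(x,\rho)$, and that this ball has at least $1-\epsilon_0$ times the Euclidean volume. Then $|\Rm|(x,t)\leq(\epsilon_0\rho)^{-2}$ for $t\leq(\epsilon_0\rho)^2$, as long as the flow is defined.
\end{Prop}

\begin{Lem}\label{lem_away}
Consider an admissible sequence.
\begin{enumerate}[(a)]
\item For every compact $D\subset\Omega$ there are $t_0,C>0$ such that on $D\times[0,t_0]$ we have $|\Rm|+\sqrt t\,|\nabla\Rm|\leq C$, and the metrics $g_i(t)$ are uniformly equivalent to $g_E$ and uniformly bounded in $C^1$.
\item Let $Z=\{0\}$. There are $\Lambda,C$ depending only on $n$ such that, uniformly on compact subsets of $\{(x,t)\in\Omega\times[0,1]:|x|\geq\Lambda\sqrt t\}$,
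\begin{gather*}
|x|^2|\Rm|+|x||\partial g_i|\leq C,\qquad|g_i-g_E|\leq Ct|x|^{-2}+o(1)\leq\tfrac12,\\
R\geq-Ct|x|^{-4}-o(1).
\end{gather*}
\end{enumerate}
\end{Lem}
\begin{proof}
For (a), apply Proposition \ref{prop_pseudo} at the points of a compact neighborhood of $D$, use Shi's local estimates, and integrate $\partial_tg=-2\Ric$ and $|\partial_t\Gamma|\leq C|\nabla\Rm|$. The same argument at scale $|x|$ gives the first line of (b). For the second line we may assume by scaling that we are at a point $x_0$ with $|x_0|=1$. On $B(x_0,\frac12)$, for a definite time, $R\geq-C$ and $\Delta|x-x_0|^2\leq C$. Since $\Box R\geq0$, the function $R+4C|x-x_0|^2+4C^2t$ is a supersolution there. It is at least $-o(1)$ on the parabolic boundary, hence also at $x_0$.
\end{proof}

\subsection{Heat kernels}

Fix a point $(\bar x,\bar t)$ of a Ricci flow, and put $\theta=\bar t-t$. Let $K=(4\pi\theta)^{-n/2}e^{-f}$ be the conjugate heat kernel based at $(\bar x,\bar t)$. Then $d\nu_t=K\,dV_t$ is a probability measure, and $h(\bar x,\bar t)=\int h\,d\nu_t$ for every bounded solution of $\Box h=0$. Set
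\[v=\big(\theta(2\Delta f-|\nabla f|^2+R)+f-n\big)K,\qquad\mathcal S=\Ric+\nabla^2f-\frac{g}{2\theta}.\]
Perelman \cite[\S9]{Per} proved that
\begin{equation}\label{eq_harnack}
v\leq0,\qquad\Box^*v=-2\theta|\mathcal S|^2K;
\end{equation}
see \cite{CTY} for complete flows with bounded curvature.

Now consider an admissible sequence. Given a nonzero $h_0\in C_0^\infty(\Omega)$ with $0\leq h_0\leq1$, extend it by zero to $M_i$, and let $h_i$ be the bounded solution of $\Box h_i=0$ with this initial value. Then $0<h_i\leq1$ for $t>0$. As each flow has bounded curvature, the sets $\{h_i\geq c\}\subset M_i\times[0,1]$ are compact for $c>0$. Zhang's gradient estimate \cite{Zhang} states that
\begin{equation}\label{eq_zhang}
|\nabla h_i|^2\leq\frac{h_i^2}{t}\log\frac1{h_i}\leq\frac1t.
\end{equation}
By Lemma \ref{lem_away}(a), $|\Delta h_0|\leq C$ for $t\leq t_0$. Thus $h_0\pm Ct$ are barriers, and
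\begin{equation}\label{eq_hshort}
|h_i-h_0|\leq Ct\quad\text{on }M_i\times[0,t_0].
\end{equation}

\begin{Lem}\label{lem_transport}
For every $c\in(0,1)$ and every base point $(\bar x,\bar t)\in M_i\times(0,1]$,
\[\iint_{\{h_i\geq c,\ t<\bar t\}}\theta|\mathcal S|^2K\,dV\,dt\leq C(c)\int_{\supp h_0}|v|\,dV_0.\]
\end{Lem}
\begin{proof}
Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,c/2]$ and $\beta(c)>0$. Then $\beta(h_i)$ has compact support and $\Box\beta(h_i)\leq0$. By \eqref{eq_harnack},
\[\frac{d}{dt}\int\beta(h_i)|v|\,dV=\int\big(|v|\,\Box\beta(h_i)+\beta(h_i)\Box^*v\big)\,dV\leq-2\theta\int\beta(h_i)|\mathcal S|^2K\,dV.\]
Integrate in time.
\end{proof}

\subsection{Recognizing Euclidean space}

The next lemma is a variant of a step in Perelman's proof (compare \cite[\S33]{KL}). We need it for limits whose curvature is only locally bounded.

\begin{Lem}\label{lem_rigid}
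Let $(M_i,g_i(t))$ be complete Ricci flows, each with bounded curvature and final time $0$, and let $K_i$ be based at $(x_i,0)$. Suppose that $\inj(x_i,0)$ is bounded below. Suppose also that for every $L$ there are $a,C>0$ such that $P_i=B_0(x_i,L)\times[-a,0]$ satisfies, for large $i$,
\[\sup_{P_i}|\Rm|\leq C,\qquad\iint_{P_i}\theta|\mathcal S_i|^2K_i\,dV\,dt=o(1).\]
Then $(M_i,g_i(0),x_i)$ converges smoothly to $(\R^n,g_E,0)$.
\end{Lem}
\begin{proof}
It suffices to identify every subsequential limit $(N,g(0),x)$. Such a limit is complete, and on each ball the flows subconverge on a time interval $(-a,0]$. Since $\int K_i\,dV=1$, interior estimates let us assume that $K_i\to K$ smoothly for $t<0$. For a test function $\varphi$ we have $|\frac{d}{dt}\int\varphi K_i\,dV|\leq\sup|\Delta\varphi|$, so $K\,dV_t\to\delta_x$ as $t\to0$. Hence $K>0$ by the strong maximum principle, and $\mathcal S=0$. The vector fields $V_t=2|t|\nabla f$ therefore satisfy
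\[\nabla V_t=\mathrm{Id}-2|t|\Ric.\]

We claim that $|V_t(x)|$ stays bounded as $t\to0$. Otherwise $V_t/|V_t(x)|$ converges near $x$, along a sequence of times, to a $g(0)$-parallel unit field $e$. The flow of $-e$ for a short time moves a small ball about $x$ isometrically onto a disjoint ball. For those times it decreases $f$, and so increases $K$. Both balls would then have mass tending to $1$, which is impossible.

Thus $V_t$ subconverges to a vector field $V$ on $N$ with $\nabla V=\mathrm{Id}$. The function $|V|^2/2$ has Hessian $g(0)$, and a complete manifold with such a function is Euclidean \cite{Tashiro}.
\end{proof}

\section{The case $n\geq4$}\label{sec_high}

Fix an admissible sequence. The assumption $n\geq4$ is used only in Lemma \ref{lem_remove}, and the rest of this section will be used again when $n=3$.

\subsection{Heat kernels at the initial time}

Let $(x_i,t_i)\in M_i\times(0,1]$ be any points with $t_i\to\bar t>0$. Let $K_i$ be based at $(x_i,t_i)$, and put $w_i=K_i(\cdot,0)^{1/2}$. With $c(\theta)=n+\frac n2\log(4\pi\theta)$, the Harnack inequality at time zero reads
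\begin{equation}\label{eq_w}
v_i=t_i(-4w_i\Delta w_i+Rw_i^2)-w_i^2\log w_i^2-c(t_i)w_i^2\leq0.
\end{equation}
Define
\[\mathcal W(g,\varphi,\theta)=\int\big(\theta(4|\nabla\varphi|^2+R\varphi^2)-\varphi^2\log\varphi^2-c(\theta)\varphi^2\big)\,dV_g.\]
For $\eta\in C_0^\infty(\Omega)$ with $0\leq\eta\leq1$, integration by parts gives
\begin{equation}\label{eq_parts}
\int\eta^2|v_i|\,dV_0+\mathcal W(g_i(0),\eta w_i,t_i)=\int w_i^2\big(4t_i|\nabla\eta|^2-\eta^2\log\eta^2\big)\,dV_0.
\end{equation}
The Euclidean logarithmic Sobolev inequality says that for all $\theta>0$,
\begin{equation}\label{eq_LSI}
\mathcal W(g_E,\varphi,\theta)\geq-m\log m,\qquad m=\int\varphi^2\,dx.
\end{equation}

\begin{Lem}\label{lem_limit}
The functions $w_i$ are bounded in $W^{1,2}_{loc}(\Omega)$. A subsequence converges in $L^2_{loc}(\Omega)$ to some $w\geq0$ with $\int w^2\,dx\leq1$ and
\begin{equation}\label{eq_sub}
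-\Delta w\leq C(1+w^{1+\frac1n})
\end{equation}
in the sense of distributions on $\Omega$.
\end{Lem}
\begin{proof}
Since $\int w_i^2\,dV_0=1$, identity \eqref{eq_parts} bounds $\mathcal W(g_i(0),\eta w_i,t_i)$ from above. On $\supp\eta$ the metrics converge to $g_E$ in $C^2$, so \eqref{eq_LSI} with $\theta=\bar t/2$ absorbs the logarithmic term into the gradient term. Thus $\eta w_i$ is bounded in $W^{1,2}$, and Rellich's theorem applies. By \eqref{eq_w}, each $w_i$ satisfies \eqref{eq_sub} for the metric $g_i(0)$ wherever $R\geq-1$, with $C=C(n,\bar t)$. This passes to the limit.
\end{proof}

\begin{Def}
An admissible sequence is \emph{tame} if every limit $w$ obtained in this way, for any subsequence and any base points, belongs to $L^\infty_{loc}(\R^n)$.
\end{Def}

Mollifying the indicator function of $\R^n\setminus Z_{s/2}$ at scale $s/4$ gives functions $0\leq\chi_s\leq1$ which vanish near $Z$, equal $1$ outside $Z_s$, and satisfy $|\partial^j\chi_s|\leq Cs^{-j}$ for $j=1,2$.

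\begin{Lem}\label{lem_remove}
If $n\geq4$, every admissible sequence is tame.
\end{Lem}
\begin{proof}
Let $\varphi\geq0$ be a test function supported in a ball $B\subset\R^n$. Then
\[\int w\,|\Delta(\chi_s\varphi)-\chi_s\Delta\varphi|\,dx\leq Cs^{-2}|Z_s\cap B|^{1/2}\|w\|_{L^2(Z_s\cap B)}\xrightarrow{s\to0}0.\]
Testing \eqref{eq_sub} against $\chi_s\varphi$, we see that it holds on all of $\R^n$. On any ball, $w$ minus the Newtonian potential of the right side of \eqref{eq_sub} is therefore subharmonic, and so locally bounded above. If $w\in L^p_{loc}$ with $p\geq2$, this potential is in $L^q_{loc}$ whenever $\frac1q>\frac1p(1+\frac1n)-\frac2n$. In particular $w\in L^q_{loc}$ for $\frac1q=\max\{\frac1p-\frac1n,0\}$. Starting from $p=2$, we reach $q=\infty$ in finitely many steps.
\end{proof}

\begin{Lem}\label{lem_defect}
Suppose that the sequence is tame. Then for all $h_0$ and $c>0$, and all base points with $t_i\geq c$,
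\begin{equation}\label{eq_defect}
\iint_{\{h_i\geq c,\ t<t_i\}}\theta|\mathcal S_i|^2K_i\,dV\,dt\to0.
\end{equation}
\end{Lem}
\begin{proof}
We may pass to a subsequence as in Lemma \ref{lem_limit}. Take $\eta=\chi_s\zeta_L$, with $s$ so small and $L$ so large that $\eta=1$ on $\supp h_0$. Since $\eta w_i$ is bounded in $W^{1,2}$, replacing $g_i(0)$ by $g_E$ changes $\mathcal W(g_i(0),\eta w_i,t_i)$ by $o(1)$. Also $\int(\eta w_i)^2dx\leq1+o(1)$, so this quantity is at least $-o(1)$ by \eqref{eq_LSI}. Hence \eqref{eq_parts} yields
\[\limsup_{i\to\infty}\int_{\supp h_0}|v_i|\,dV_0\leq\int w^2\big(4\bar t\,|\nabla\eta|^2-\eta^2\log\eta^2\big)\,dx.\]
The function $w$ is bounded on $B(0,2L)$, and $\int_{B(0,2L)}|\nabla\chi_s|^2dx=O(s)$ in all dimensions. As $w\in L^2$, the right side tends to zero when first $s\to0$ and then $L\to\infty$. Now apply Lemma \ref{lem_transport}.
\end{proof}

\subsection{Convergence}

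We have no control of distances near $Z$, so we localize with the functions $h_i$ instead. Set
\[\omega_i=\min\{h_i,t\},\qquad Q_i=|\Rm|+\inj^{-2}.\]

\begin{Lem}\label{lem_bound}
If the sequence is tame, then $\limsup_i\sup_{\{\omega_i\geq2c\}}Q_i<\infty$ for every $c>0$.
\end{Lem}
\begin{proof}
The supremum of $(\omega_i-c)_+^2Q_i$ is finite for each $i$, because $\{\omega_i\geq c\}$ is compact. Suppose that it tends to infinity along a subsequence. Choose $(x_i,t_i)$ where half of it is attained or exceeded, and put $d_i=\omega_i(x_i,t_i)-c\leq1$ and $q_i=Q_i(x_i,t_i)$. Then $d_i^2q_i\to\infty$, and
\[Q_i\leq8q_i\quad\text{on }G_i=\{\omega_i\geq c+d_i/2\}.\]
Pass to the flows $q_ig_i(t_i+t/q_i)$, $t\in[-1,0]$. The corresponding original times exceed $c+d_i/2$. By \eqref{eq_zhang}, in the new metrics $|\nabla h_i|\leq(cq_i)^{-1/2}=o(d_i)$.

Fix $L\geq1$ and let $B$ be the closed ball of radius $L$ about $x_i$ at time $0$. We claim that $B\times[-1,0]\subset G_i$. The gradient bound gives $B\times\{0\}\subset G_i$. Let $a\leq1$ be maximal with $B\times[-a,0]\subset G_i$. On this set $|\Rm|\leq8$, so the metrics are uniformly equivalent, and at each time the oscillation of $h_i$ on $B$ is $o(d_i)$. Let $\varphi=(1-d_0(x_i,\cdot))_+$, and let $m(t)$ be the average of $h_i$ with respect to $\varphi\,dV_t$. Then
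\[m'(t)\int\varphi\,dV=-\int\langle\nabla\varphi,\nabla h_i\rangle\,dV-\int\varphi R\,(h_i-m)\,dV.\]
Volume comparison gives $\int|\nabla\varphi|\,dV\leq C\int\varphi\,dV$, so $m'=o(d_i)$. It follows that $h_i\geq c+d_i-o(d_i)$ on $B\times[-a,0]$, and maximality forces $a=1$.

The integral in \eqref{eq_defect} is scale invariant. By Lemma \ref{lem_rigid}, the rescaled final slices converge to $\R^n$. This contradicts $|\Rm|+\inj^{-2}=1$ at their base points.
\end{proof}

\begin{Prop}\label{prop_tame}
The conclusion of Theorem \ref{thm_local} holds for every tame sequence.
\end{Prop}
\begin{proof}
Fix $p\in\Omega$ and choose $h_0$ with $h_0(p)=1$. By \eqref{eq_hshort}, for every sufficiently small $t_1>0$ we have $h_i(p,t)\geq\frac12$ on $[0,t_1]$. By \eqref{eq_zhang}, the function $\sqrt{\log(1/h_i)}$ is $\frac1{2\sqrt t}$-Lipschitz. Hence $h_i\geq c(L,t_1)>0$ on $B_t(p,2L)$ for $t\in[t_1/2,t_1]$, and $Q_i$ is bounded there by Lemma \ref{lem_bound}. This curvature bound shows that the region contains $B_{t_1}(p,L)\times[t_1-a,t_1]$ for some $a>0$ independent of $i$. Lemmas \ref{lem_defect} and \ref{lem_rigid} now imply that $(M_i,g_i(t_1),p)$ converges to $\R^n$.

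Apply Proposition \ref{prop_pseudo} from time $t_1$, with arbitrarily large $\rho$. We obtain $\Rm\to0$ uniformly on $B_{t_1}(p,L)\times[t_1,1]$ for every $L$, so $(M_i,g_i(1),p)$ also converges smoothly to $\R^n$. Since $t_1$ can be taken arbitrarily small, $\Rm$ and $\nabla\Rm$ tend to zero near $p$, locally uniformly in $t\in(0,1]$. Together with the integrable bounds of Lemma \ref{lem_away}(a), this shows that $g_i(1)-g_i(0)\to0$ in $C^1$ near $p$. As $p$ was arbitrary, $\Phi_i^*g_i(1)\to g_E$ in $C^1_{loc}(\Omega)$.

Let $\Psi_i$ be embeddings which realize the convergence for one choice of $p$. The set $\Omega$ is connected, since $Z$ has zero $(n-1)$-dimensional measure. Its compact subsets therefore stay at bounded $g_i(1)$-distance from $p$, and $F_i=\Psi_i^{-1}\circ\Phi_i$ is defined on them. Each $F_i$ is an isometry between two metrics which tend to $g_E$ in $C^1_{loc}$. Thus $dF_i$ is asymptotically orthogonal, and $\partial^2F_i\to0$ by the transformation rule for Christoffel symbols. After composing $\Psi_i$ with suitable rigid motions, $F_i\to\mathrm{id}$.
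\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local} for $n\geq4$]
Combine Lemma \ref{lem_remove} and Proposition \ref{prop_tame}.
\end{proof}

\section{The case $n=3$}\label{sec_three}

We now show that admissible sequences are also tame when $n=3$ and $Z=\{0\}$.

\subsection{The volume enclosed by a sphere}

We use the following form of the existence theorem for minimal spheres. We write $|u|$ for the area of a map $u$.

\begin{Prop}[{\cite[\S5]{SU}, \cite{MY80,MY82}}]\label{prop_SU}
Let $N$ be a compact Riemannian $3$-manifold whose boundary is empty or strictly mean convex, and let $u:S^2\to N$ be smooth. Then $u$ is homologous in $N$ to a finite, possibly empty, sum of branched minimal spheres, each of area at most $|u|$.
\end{Prop}

The mean convex case reduces to the convex case by attaching a collar foliated by strictly mean convex surfaces, which no closed minimal surface can enter.

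\begin{Lem}\label{lem_sphere}
For every $A>0$ there are $T>1$ and $V_0>0$ with the following property. Let $(M^3,g(t))$, $t\in[0,T]$, be a Ricci flow of bounded geometry, and let $\Sigma\subset M$ be an embedded sphere of area at most $A$ at time $1$. Then $\Sigma$ bounds a compact domain whose volume at time $T$ is at most $V_0$.
\end{Lem}
\begin{proof}
The area element of a plane $\Pi$ has logarithmic derivative $-\frac12R-\sec(\Pi)$. Put $\mu=-2\min\sec$. The Hamilton--Ivey estimate \cite{Ham99,CLN} gives $R\geq\mu(\log(t\mu)-3)$ where $\mu>0$, so $R\geq\mu$ where $t\mu\geq e^4$. Together with \eqref{eq_Rlower}, this bounds the logarithmic derivative by $30/t$. Consequently, for every compact smooth domain $N$, the quantity
\[\mathcal B_t(N)=t^{-30}\big(|\partial N|_t+\kappa|N|_t\big),\qquad\kappa=\frac{1}{4\sqrt t},\]
is nonincreasing in $t$.

A \emph{configuration} consists of a compact smooth domain $N$, possibly disconnected, with $\Sigma$ in its interior, and smooth maps $u_1,\dots,u_l:S^2\to N$, $l\geq0$, such that $[\Sigma]=\sum[u_j]$ in $H_2(N;\mathbb Z_2)$. Its \emph{cost} at time $t$ is $\mathcal B_t(N)+\max_j|u_j|_t$, the maximum being zero if $l=0$. Let $\mathcal A(t)$ be the infimum of the cost. It is locally Lipschitz on $[1,T]$, and thin neighborhoods of $\Sigma$ show that $\mathcal A(1)\leq3A$.

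Fix $t$, a configuration, and a small $\eta>0$. We improve the configuration in two steps.

First we enlarge $N$. Choose a vector field $W$ with $|W|\leq1$ which extends the outer unit normal of $\partial N$. Choose a smooth function $\psi\leq\kappa$, equal to $\kappa$ outside a compact set, with $\psi<-\operatorname{div}W$ on $N$ and $\int_{M\setminus N}|\psi-\kappa|\leq\eta$. Let $N'$ minimize $J(E)=|\partial E|+\int_E\psi$ among sets of finite volume and perimeter. By the standard theory \cite{Maggi}, $N'$ exists and has smooth boundary of mean curvature $-\psi\geq-\kappa$. It is compact by the density estimates and bounded geometry. We have
\[|\partial(N'\cup N)|-|\partial N'|\leq|\partial N|-|\partial(N'\cap N)|\leq\int_{N\setminus N'}\operatorname{div}W,\]
so $J(N'\cup N)<J(N')$ unless $N\subset N'$. Thus $N\subset N'$, and $J(N')\leq J(N)$ gives $\mathcal B_t(N')\leq\mathcal B_t(N)+\eta$.

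Next we replace the spheres. Choose $\xi\in C^\infty(N')$ with $|\xi|\leq\eta$ and $|\nabla\xi|\leq\kappa$, whose outer normal derivative equals $\kappa$. Then $\partial N'$ is strictly mean convex for $e^{2\xi}g(t)$. Apply Proposition \ref{prop_SU} in this metric to each $u_j$. With respect to $g(t)$, the new spheres have area at most $e^{4\eta}\max_j|u_j|_t$ and mean curvature $|H|\leq2\kappa$. The Gauss curvature of such a sphere $u$ is at most $\sec+H^2/4$. Its integral is at least $4\pi$, by the Gauss--Bonnet formula with branch points. Hence, at time $t$,
\[\frac{d}{dt}|u|_t\leq-4\pi+\int_u\Big(\frac{H^2}{4}-\frac R2\Big)\leq-4\pi+\frac{13}{16t}|u|_t.\]
By Shi's estimates, $|\frac{d^2}{dt^2}|u|_t|\leq C|u|_t$ on $[1,T]$, where $C$ depends on the flow but not on $u$.

Call $t$ \emph{terminal} if some configuration with $l=0$ has cost at most $\mathcal A(t)+1$. If $t<T$ is not terminal, we apply the two steps to a minimizing sequence, with $\eta\to0$. We obtain, for the upper right derivative,
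\[\mathcal A'(t)\leq-4\pi+\frac{13}{16t}\mathcal A(t).\]
Up to the infimum of the terminal times, therefore,
\[0\leq t^{-13/16}\mathcal A(t)\leq3A-\tfrac{64\pi}{3}\big(t^{3/16}-1\big).\]
Choose $T=T(A)$ so that the right side is negative at $t=T$. Then there is a terminal time $t\leq T$ with $\mathcal A(t)\leq3AT+1$. At this time $\Sigma$ is null-homologous in a domain $N$ whose volume is bounded in terms of $A$, so it bounds a compact domain inside $N$. By \eqref{eq_Rlower}, volumes grow by at most a factor $T^{3/2}$ between times $t$ and $T$.
\end{proof}

\begin{Cor}\label{cor_volume}
Consider an admissible sequence. For every $\rho>0$, the sphere $\{|x|=\rho\}$ bounds a compact domain $D_i(\rho)\subset M_i$ on its inner side. There is a universal $C$ such that for all small $t>0$,
\[\limsup_{i\to\infty}|D_i(\Lambda\sqrt t)|_t\leq Ct^{3/2}.\]
\end{Cor}
\begin{proof}
Take $A=8\pi\Lambda^2$ in Lemma \ref{lem_sphere}, and put $t'=t/T$. By Lemma \ref{lem_away}(b) and scaling, $\{|x|=\Lambda\sqrt{t'}\}$ bounds a compact domain of volume at most $V_0t^{3/2}$ at time $t$. For small $t$ this domain is too small to contain $\{\Lambda\leq|x|\leq2\Lambda\}$, so it lies on the inner side. The domains $D_i(\rho)$ differ from it by annuli. The annulus $\{\Lambda\sqrt{t'}\leq|x|\leq\Lambda\sqrt t\}$ has volume $O(t^{3/2})$ at time $t'$, and hence at time $t$ by \eqref{eq_Rlower}.
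\end{proof}

\subsection{The negative part of the scalar curvature}

Put $R_-=\max\{-R,0\}$ and $\phi=R_-^{3/4}$. From $\Box R\geq\frac23R^2$ we obtain, in the weak sense,
\[\Box\phi^2\leq-R_-\phi^2-\tfrac43|\nabla\phi|^2.\]
The first term on the right cancels the growth of the volume form. For $L\geq\Lambda$, extend $\zeta_L$ by $1$ on $D_i(L)$ and by $0$ outside $D_i(2L)$. By Lemma \ref{lem_away}(b), $\int\phi^2|\Delta\zeta_L|\,dV\leq CL^{-5}+o(1)$ uniformly in $t\in[0,1]$. Hence the scale invariant quantity
\[\mathcal D_i(a,b,L)=\int_a^b\int_{D_i(L)}|\nabla\phi|^2\,dV\,dt\]
satisfies, uniformly in $a\in(0,1)$,
\begin{equation}\label{eq_mono}
\mathcal D_i(a,1,L)\leq\int_{D_i(2L)}\phi^2\,dV_a+CL^{-5}+o(1).
\end{equation}
The same lemma gives, for fixed $t$ and $L$ and uniformly in $\rho\geq\Lambda$,
\begin{equation}\label{eq_annulus}
\int_{\{\rho\sqrt t\leq|x|\leq2L\}}\phi^2\,dV_t\leq C\rho^{-3}+o(1).
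\end{equation}
We will show that the condition
\begin{equation}\label{eq_D}
\mathcal D_i(a,1,L)\to0\quad\text{for all }a\in(0,1),\ L\geq\Lambda
\end{equation}
implies tameness, and then that it always holds. We need three facts about heat kernels. They were stated for closed flows, and hold for complete flows with bounded curvature \cite[Appendix]{Bam21}.

\begin{Prop}[{\cite{HN}, \cite[\S\S5, 7]{Bam20}}]\label{prop_nash}
Let $K,f,\nu$ be based at $(\bar x,\bar t)$, let $0<s<\bar t\leq1$, and put $\bar f(s)=\int f\,d\nu_s$.
\begin{enumerate}[(a)]
\item $\operatorname{Var}_{\nu_s}(\psi)\leq2(\bar t-s)\int|\nabla\psi|^2d\nu_s$ for all bounded $\psi\in W^{1,2}_{loc}$.
\item $\operatorname{Var}_{\nu_s}(f)\leq n+n/s$.
\item $K(\cdot,t)\leq C(n,s)(\bar t-t)^{-n/2}e^{-\bar f(s)}$ for $t\in[s,\bar t)$.
\end{enumerate}
\end{Prop}

In (b) and (c) we have used \eqref{eq_Rlower}, and in (c) also the monotonicity of the Nash entropy $\bar f-\frac n2$.

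\begin{Lem}\label{lem_Dtame}
An admissible sequence which satisfies \eqref{eq_D} is tame.
\end{Lem}
\begin{proof}
Fix $h_0$ and $c>0$, put $D=\supp h_0$, and take base points with $\omega_i(x_i,t_i)\geq c$. We first claim that for every small $s>0$,
\begin{equation}\label{eq_Kbound}
K_i\leq C(s)\quad\text{on }M_i\times[s,t_i/2].
\end{equation}
By \eqref{eq_hshort}, $c\leq\int h_i\,d\nu_s\leq\nu_s(D)+Cs$, so $\nu_s(D)\geq c/2$ for small $s$. Lemma \ref{lem_away}(a), the local mean value inequality and $\int K_i\,dV=1$ bound $K_i(\cdot,s)$ on $D$. Thus $f\geq-C$ on a set of $\nu_s$-measure at least $c/2$. By Proposition \ref{prop_nash}(b), $\bar f(s)$ is bounded below, and (c) gives \eqref{eq_Kbound}.

Next we claim that $R_-(x_i,t_i)\to0$, which means that
\begin{equation}\label{eq_Rzero}
\sup_{\{\omega_i\geq c\}}R_-\to0.
\end{equation}
Fix $s$ small and $L$ large. By \eqref{eq_D}, there are $s_i\in[s/2,s]$ at which $\int_{D_i(2L)}|\nabla\phi|^2dV\to0$. At these times $\phi\leq m:=(3/s)^{3/4}$. Let
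\[\psi=\zeta_L\phi+(1-\zeta_L)m\geq\phi.\]
By \eqref{eq_Kbound} and Proposition \ref{prop_nash}(a), $\operatorname{Var}_{\nu_{s_i}}(\psi)\leq Cm^2L^{-2}+o(1)$. On $D$, which has measure at least $c/2$, Lemma \ref{lem_away}(b) gives $\psi\leq Cs^{3/4}+o(1)$. Since $R(x_i,t_i)\geq\int R\,d\nu_{s_i}$, Jensen's inequality yields
\[\phi^2(x_i,t_i)\leq\int\psi^2\,d\nu_{s_i}\leq Cs^{3/2}+Cm^2L^{-2}+o(1),\]
with $C$ independent of $s$ and $L$. Letting $i\to\infty$, then $L\to\infty$, then $s\to0$ proves \eqref{eq_Rzero}.

Now let $w\not\equiv0$ be a limit as in Lemma \ref{lem_limit}, with base points $(x_i,t_i)$. For every $h_0$ we have $h_i(x_i,t_i)\to\int h_0w^2dx$. This is positive for some $h_0$, so \eqref{eq_Kbound} gives a constant $C_*$ with $K_i(\cdot,t_i/2)\leq C_*$.

With $C_*$ fixed, let $h_0$ and $c>0$ be arbitrary, and let $\sigma_i(t)$ be the supremum of $R_-$ on $\{h_i(\cdot,t)\geq c\}$. For small $t$ this set lies in $\supp h_0$ by \eqref{eq_hshort}, so $\sigma_i$ is uniformly bounded there. By \eqref{eq_Rzero}, $\sigma_i\to0$ locally uniformly on $(0,1]$. Thus $\int_0^1\sigma_i\,dt\to0$. The function $(h_i-c)_+$ is a compactly supported subsolution, so
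\[\frac{d}{dt}\int(h_i-c)_+\,dV\leq\sigma_i\int(h_i-c)_+\,dV.\]
It follows that
\[h_i(x_i,t_i)=\int h_i\,d\nu_{t_i/2}\leq c+C_*(1+o(1))\int h_0\,dx.\]
Letting $i\to\infty$ and $c\to0$, we get $\int h_0w^2dx\leq C_*\int h_0\,dx$. Hence $w^2\leq C_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local} for $n=3$]
By Lemma \ref{lem_Dtame} and Proposition \ref{prop_tame}, it is enough to prove \eqref{eq_D}. For this it suffices to show that every admissible sequence has a subsequence satisfying \eqref{eq_D}.

Corollary \ref{cor_volume}, \eqref{eq_Rlower} and \eqref{eq_annulus} bound $\limsup_i\int_{D_i(2\Lambda)}\phi^2dV_a$ independently of small $a$. By \eqref{eq_mono}, we may therefore pass to a subsequence such that
\[\mathcal D_i(2^{-k-1},2^{-k},\Lambda)\to d_k\ \text{ for every }k,\qquad\sum_kd_k<\infty.\]
Put $\lambda_j=2^{-j}$, and choose $i_j$ increasing so fast that:
\begin{enumerate}[(i)]
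\item the flows $\lambda_j^{-1}g_{i_j}(\lambda_jt)$, with the embeddings $\Phi_{i_j}(\sqrt{\lambda_j}\,\cdot)$, are admissible;
\item $\mathcal D_{i_j}(\lambda_j^2,\lambda_j,\Lambda)\leq\sum_{k\geq j}d_k+1/j$;
\item for $i=i_j$, $t=\lambda_j$ and $L=j$, the error term in \eqref{eq_annulus} is at most $1/j$.
\end{enumerate}
By (ii) and scale invariance, the sequence in (i) satisfies \eqref{eq_D}. The conclusion of Theorem \ref{thm_local} thus holds for it. For each $\rho$, the domains $D_{i_j}(\rho\sqrt{\lambda_j})$ at time $\lambda_j$ then converge after rescaling to a flat ball, so the scale invariant integral of $\phi^2$ over them tends to zero. Using (iii) and letting $\rho\to\infty$, we find that
\[\int_{D_{i_j}(2L)}\phi^2\,dV_{\lambda_j}\to0\quad\text{for every }L.\]
Now \eqref{eq_mono} gives $\limsup_j\mathcal D_{i_j}(\lambda_j,1,L)\leq CL^{-5}$. The left side is nondecreasing in $L$, so it vanishes. This is \eqref{eq_D} for the subsequence $i_j$.
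\end{proof}

\section{Closed and asymptotically flat manifolds}\label{sec_global}

We use the stability of the Ricci flow under $C^0$ perturbations. It follows from the short time estimates for the Ricci--DeTurck flow in the works cited, together with smooth dependence on the data at positive times.

\begin{Prop}[\cite{Sim02,KoLa,BG}]\label{prop_C0}
Let $g(t)$, $t\in[0,T]$, be a Ricci flow on a closed manifold $X$, and let $\hat g_j$ be smooth metrics converging to $g(0)$ in $C^0$. For large $j$, the Ricci flows starting from $\hat g_j$ exist on $[0,T]$. After pullback by time independent diffeomorphisms, they converge to $g(t)$ in $C^\infty_{loc}(X\times(0,T])$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm_closed}]
Suppose that $(M_j,\tilde g_j(t),\Phi_j,s_j)$ is a counterexample for $\delta=1/j$. Then the flow exists beyond $t_j=js_j^2\leq1/j$. We will find diffeomorphisms $G_j:X\to M_j$ with $G_j^*\tilde g_j(t_j)\to g(0)$ in $C^0$. Since $t_j\to0$, Proposition \ref{prop_C0} then shows that (2) holds for large $j$, a contradiction.

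Give $X$ the metric $t_j^{-1}g(0)$ and $M_j$ the metric $t_j^{-1}\tilde g_j(t_j)$. In these units $\Phi_j$ is defined outside the $j^{-1/2}$-neighborhood of $Z$. Let $x_j\in X$ be arbitrary, and use normal coordinates at $x_j$. Along a subsequence, $Z$ converges locally in the Hausdorff sense to a closed set $Z_\infty\subset\R^n$. If $n\geq4$, then $Z_\infty$ satisfies the hypothesis of Theorem \ref{thm_local} by \eqref{eq_thin}, which also holds for finite sets. If $n=3$, then $Z_\infty$ has at most one point. In both cases Theorem \ref{thm_local} applies to the flows $t_j^{-1}\tilde g_j(t_jt)$. It provides charts of $M_j$, of radius tending to infinity, in which the metrics converge smoothly to $g_E$ and $\Phi_j\to\mathrm{id}$ away from $Z_\infty$.

Fix a small $\sigma>0$ and a smooth function $b\geq0$ supported in $[0,1)$ and equal to $1$ near $0$. For $x\in X$, let $G_j(x)$ be the center of mass \cite{Karcher}, that is, the minimum point of
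\[z\mapsto\int_{\{d(y,Z)\geq\sigma\}}d(z,\Phi_j(y))^2\,b(d(x,y))\,dV(y),\qquad z\in M_j.\]
In the above charts, for $x\in B(x_j,L)$ and $j$ large, this minimum is unique and nondegenerate, so $G_j$ is smooth. The Euclidean center of mass of $b(|x-y|)\,dy$ is $x$, and the omitted set has volume at most $C\sigma^3$ in every unit ball. Therefore
\begin{equation}\label{eq_G}
\limsup_{j\to\infty}\|G_j-\mathrm{id}\|_{C^1(B(0,L))}\leq C\sigma^3,
\end{equation}
with $C$ independent of $L$, $\sigma$ and the points $x_j$. As these points were arbitrary, for large $j$ the map $G_j$ is defined on all of $X$, is a local diffeomorphism, and distorts the metric by at most $C\sigma^3$. Since $X$ is closed and $M_j$ is connected, it is onto.

Suppose that $G_j(x_j)=G_j(y_j)$ with $x_j\neq y_j$ for infinitely many $j$. By \eqref{eq_G}, $d(x_j,y_j)\to\infty$. But the images under $\Phi_j$ of $B(x_j,1)\setminus Z_\sigma$ and of $B(y_j,1)\setminus Z_\sigma$ each fill more than half the volume of $B(G_j(x_j),1)$. This contradicts the injectivity of $\Phi_j$. Hence $G_j$ is a diffeomorphism, and it remains to let $\sigma\to0$ slowly with $j$.
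\end{proof}

\begin{Cor}\label{cor_removable}
Let $X$, $g(t)$ and $Z$ be as in Theorem \ref{thm_closed}. Let $(M^n,\tilde g(t))$, $t\in(0,T]$, be a Ricci flow with bounded geometry on compact time intervals. Suppose that there is an embedding $\Phi:X\setminus Z\to M$ with $\Phi^*\tilde g(t)\to g(0)$ in $C^2_{loc}$ as $t\to0$. Then $(M,\tilde g(t))$ is isometric to $(X,g(t))$ for all $t\in(0,T)$.
\end{Cor}
\begin{proof}
Given $\epsilon$, take $\delta$ from Theorem \ref{thm_closed} and $s\leq\delta$ with $s^2/\delta<T/2$. The theorem applies to the initial metric $\tilde g(t')$ for all small $t'$, and (1) is excluded. Let $t'\to0$ and $\epsilon\to0$, and apply the Arzel\`a--Ascoli theorem to the resulting diffeomorphisms.
\end{proof}

In particular, if $Z\neq\emptyset$, no such flow makes $X\setminus Z$ instantaneously complete. On surfaces, by contrast, an instantaneously complete Ricci flow always exists \cite{GT}.

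\begin{proof}[Proof of Theorem \ref{thm_AF}]
It suffices to prove the last assertion at all times $t\geq\rho^2/\delta$ at which the flow exists, since the curvature bound then rules out a finite singular time. Suppose that it fails for a sequence with $\delta_i\to0$, and rescale so that it fails at time $1$. Then $\rho_i^2\leq\delta_i$, so the end charts $\Phi_i$ make the sequence admissible with $Z=\{0\}$. The hypothesis holds on the whole end. Hence, for large $L$, Proposition \ref{prop_pseudo} gives
\[|\Rm|(\cdot,1)\leq CL^{-2},\qquad|\Phi_i^*g_i(1)-g_E|\leq C(\delta_i+L^{-2})\quad\text{on }\{|x|\geq L\}.\]
Let $\Psi_i$ be given by Theorem \ref{thm_local}, put $F_i=\Psi_i^{-1}\circ\Phi_i$, and define $G_i:\R^n\to M_i$ by
\[G_i(x)=\begin{cases}\Psi_i\big(\zeta_L(x)x+(1-\zeta_L(x))F_i(x)\big),&|x|\leq2L,\\ \Phi_i(x),&|x|\geq2L.\end{cases}\]
The metric $G_i^*g_i(1)$ is within $CL^{-2}+o(1)$ of $g_E$, and its curvature is at most $CL^{-2}+o(1)$. It is complete, so $G_i$ is a covering map. Each of the two pieces of $G_i$ is an embedding. The set $\Phi_i(\{|x|>2L\})$ is connected, avoids the boundary of $G_i(\{|x|\leq2L\})$, and contains points outside this ball, so it is disjoint from the ball. Thus $G_i$ is a diffeomorphism. Taking first $L$ and then $i$ large gives a contradiction.
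\end{proof}

\begin{thebibliography}{CCW22}

\bibitem[AK04]{AK}
S.~Angenent and D.~Knopf. An example of neckpinching for Ricci flow on $S^{n+1}$. \emph{Math. Res. Lett.}, 11:493--518, 2004.

\bibitem[Bam20]{Bam20}
R.~Bamler. Entropy and heat kernel bounds on a Ricci flow background. arXiv:2008.07093.

\bibitem[Bam21]{Bam21}
R.~Bamler. On the fundamental group of non-collapsed ancient Ricci flows. arXiv:2110.02254.

\bibitem[BF83]{BF}
H.~Brezis and A.~Friedman. Nonlinear parabolic equations involving measures as initial conditions. \emph{J. Math. Pures Appl.}, 62:73--97, 1983.

\bibitem[BG19]{BG}
P.~Burkhardt-Guim. Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow. \emph{Geom. Funct. Anal.}, 29:1703--1772, 2019.

\bibitem[CCW22]{CCW}
G.~Carron, E.~Chen, and Y.~Wang. The Yamabe flow on asymptotically Euclidean manifolds with nonpositive Yamabe constant. arXiv preprint, 2022.

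\bibitem[Cha23]{Chan}
P.-Y.~Chan. Curvature estimates and gap theorems for expanding Ricci solitons. \emph{Int. Math. Res. Not.}, 2023.

\bibitem[Che19]{EC}
E.~Chen. Convergence of the Ricci flow on asymptotically flat manifolds with integral curvature pinching. arXiv preprint, 2019.

\bibitem[CLN06]{CLN}
B.~Chow, P.~Lu, and L.~Ni. \emph{Hamilton's Ricci flow}. Amer. Math. Soc., 2006.

\bibitem[CM05]{CM}
T.~Colding and W.~Minicozzi. Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman. \emph{J. Amer. Math. Soc.}, 18:561--569, 2005.

\bibitem[CTY11]{CTY}
A.~Chau, L.-F.~Tam, and C.~Yu. Pseudolocality for the Ricci flow and applications. \emph{Canad. J. Math.}, 63:55--85, 2011.

\bibitem[CW21]{CW}
E.~Chen and Y.~Wang. The Yamabe flow on asymptotically flat manifolds. arXiv:2102.07717.

\bibitem[CZ06]{CZ}
B.-L.~Chen and X.-P.~Zhu. Uniqueness of the Ricci flow on complete noncompact manifolds. \emph{J. Differential Geom.}, 74:119--154, 2006.

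\bibitem[GT11]{GT}
G.~Giesen and P.~Topping. Existence of Ricci flows of incomplete surfaces. \emph{Comm. Partial Differential Equations}, 36:1860--1880, 2011.

\bibitem[Ham95]{Ham95}
R.~Hamilton. The formation of singularities in the Ricci flow. \emph{Surveys in Differential Geometry}, 2:7--136, 1995.

\bibitem[Ham99]{Ham99}
R.~Hamilton. Non-singular solutions of the Ricci flow on three-manifolds. \emph{Comm. Anal. Geom.}, 7:695--729, 1999.

\bibitem[HN14]{HN}
H.-J.~Hein and A.~Naber. New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow. \emph{Comm. Pure Appl. Math.}, 67:1543--1561, 2014.

\bibitem[Kar77]{Karcher}
H.~Karcher. Riemannian center of mass and mollifier smoothing. \emph{Comm. Pure Appl. Math.}, 30:509--541, 1977.

\bibitem[KL08]{KL}
B.~Kleiner and J.~Lott. Notes on Perelman's papers. \emph{Geom. Topol.}, 12:2587--2855, 2008.

\bibitem[KL12]{KoLa}
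H.~Koch and T.~Lamm. Geometric flows with rough initial data. \emph{Asian J. Math.}, 16:209--235, 2012.

\bibitem[Li18]{Li}
Y.~Li. Ricci flow on asymptotically Euclidean manifolds. \emph{Geom. Topol.}, 22:1837--1891, 2018.

\bibitem[LT21]{LT}
M.-C.~Lee and L.-F.~Tam. Continuous metrics and a conjecture of Schoen. arXiv preprint, 2021.

\bibitem[Lu10]{Lu}
P.~Lu. A local curvature bound in Ricci flow. \emph{Geom. Topol.}, 14:1095--1110, 2010.

\bibitem[Mag12]{Maggi}
F.~Maggi. \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem[MY80]{MY80}
W.~Meeks and S.-T.~Yau. Topology of three-dimensional manifolds and the embedding problems in minimal surface theory. \emph{Ann. of Math.}, 112:441--484, 1980.

\bibitem[MY82]{MY82}
W.~Meeks and S.-T.~Yau. The existence of embedded minimal surfaces and the problem of uniqueness. \emph{Math. Z.}, 179:151--168, 1982.

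\bibitem[Per02]{Per}
G.~Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

\bibitem[Sch19]{Schulz}
M.~Schulz. Incomplete Yamabe flows and removable singularities. arXiv:1907.02059.

\bibitem[Shi89]{Shi}
W.-X.~Shi. Deforming the metric on complete Riemannian manifolds. \emph{J. Differential Geom.}, 30:223--301, 1989.

\bibitem[Sim00]{Sim00}
M.~Simon. A class of Riemannian manifolds that pinch when evolved by Ricci flow. \emph{Manuscripta Math.}, 101:89--114, 2000.

\bibitem[Sim02]{Sim02}
M.~Simon. Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature. \emph{Comm. Anal. Geom.}, 10:1033--1074, 2002.

\bibitem[SU81]{SU}
J.~Sacks and K.~Uhlenbeck. The existence of minimal immersions of 2-spheres. \emph{Ann. of Math.}, 113:1--24, 1981.

\bibitem[Tas65]{Tashiro}
Y.~Tashiro. Complete Riemannian manifolds and some vector fields. \emph{Trans. Amer. Math. Soc.}, 117:251--275, 1965.

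\bibitem[Zha06]{Zhang}
Q.~S.~Zhang. Some gradient estimates for the heat equation on domains and for an equation by Perelman. \emph{Int. Math. Res. Not.}, Art. ID 92314, 2006.

\end{thebibliography}

\end{document}
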